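\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\E}[1]{\mathcal{E}^{GG}_{#1}}
\newcommand{\Rc}{\mathcal{R}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{MainTheorem}[Theorem]{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Openproblem}[Theorem]{Open problem}
\numberwithin{equation}{section}
\begin{document}

\title[The optimal jet order]{Algebraic differential equations on projective
hypersurfaces of general type:\\ the optimal jet order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Merker proved that every smooth hypersurface $X^n\subset\P^{n+1}(\C)$ of degree
$d\geqslant n+3$ carries negatively twisted jet differentials of some large
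order. We determine, up to a factor polynomial in $n$, the least order that
works for all these hypersurfaces. Uniformly in $n$ and $d$, it equals:
\[
n^{\frac{n}{d-n-2}+O(1)}.
\]
In degree $n+3$, an order $O(n^{n+4}\log n)$ always suffices, while a very
general hypersurface has no jet differential of positive weight below the
order $n^{n-O(1)}$.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

Let $X\subset\P^{n+1}(\C)$ be a smooth hypersurface of dimension
$n\geqslant2$ and degree $d$. Its canonical bundle is $\Oc_X(\delta)$, where:
\[
\delta:=d-n-2,
\]
and we assume throughout that $\delta\geqslant1$. Green and
Griffiths~\cite{GG} conjectured that the entire curves of $X$ are
algebraically degenerate, and they introduced the bundles
$\E{\kappa,m}T_X^*$ of jet differentials of order $\kappa$ and weight $m$.
Each global section of $\E{\kappa,m}T_X^*\otimes\Oc_X(-1)$ is a differential
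equation satisfied by all entire curves $\C\to X$ (see~\cite{Dem97}).

Merker~\cite{Mer} proved that nonzero such sections exist when
$m\gg\kappa\gg1$. His hypothesis $d\geqslant n+3$ is optimal, but he gives no
value for $\kappa$. This leaves one question about the theorem: how large must
the order be? Denote by $\kappa_{n,d}$ the least $\kappa$ such that every
smooth $X$ of dimension $n$ and degree $d$ carries a nonzero section of
$\E{\kappa,m}T_X^*\otimes\Oc_X(-1)$ for some $m$.

\begin{MainTheorem}\label{main}
Let $n\geqslant2$ and $d\geqslant n+3$.

\smallskip
{\sf Firstly:} if
\begin{equation}\label{explicit}
\kappa\;\geqslant\;150\,\Big\lceil\frac{(n+1)\log d}{\delta}\Big\rceil\,d^{\,d/\delta},
\end{equation}
then for every smooth hypersurface $X\subset\P^{n+1}$ of degree $\geqslant d$
there is $c>0$ with:
\[
h^0\big(X,\,\E{\kappa,m}T_X^*\otimes\Oc_X(-1)\big)\geqslant c\,m^{(\kappa+1)n-1}
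\qquad(m\gg1).
\]
For some $m$, one of the nonzero sections is invariant under
reparametrization.

\smallskip
{\sf Secondly:} there is an absolute constant ${\sf C}$ such that, for a very
general hypersurface $X\subset\P^{n+1}$ of degree $d$:
\[
H^0\big(X,\,\E{\kappa,m}T_X^*\big)=0
\qquad\text{for all }m\geqslant1\text{ and all }\kappa<n^{\frac n\delta-{\sf C}}.
\]

Consequently, after enlarging the absolute constant:
\begin{equation}\label{twosided}
n^{\frac{n}{d-n-2}-{\sf C}}\;\leqslant\;\kappa_{n,d}\;\leqslant\;n^{\frac{n}{d-n-2}+{\sf C}}.
\end{equation}
\end{MainTheorem}

Demailly~\cite{Dem11} extended Merker's theorem to all projective manifolds of
general type by holomorphic Morse inequalities, and Cadorel~\cite{Cad26} gave
an algebraic proof. For hypersurfaces, Demailly made the order
explicit~\cite{Dem12}. His bound has the shape
$\exp\big(c\,n^{n+1/2}((d+1)/\delta)^n\big)$, which is doubly exponential in
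$n$, and it is the only earlier explicit bound we know that covers all
$d\geqslant n+3$. For $d$ very large, Diverio~\cite{Div09} showed that the
order $n$ suffices. By B\'erczi--Kirwan~\cite{BK} and Cadorel~\cite{Cad24},
this holds once $d$ exceeds a constant times $n^4$.

In the other direction, Diverio~\cite{Div08} proved that
$\kappa_{n,d}\geqslant n$. We know of no better lower bound in high
dimension. For surfaces, vanishing results for twisted $2$-jet differentials
appear in~\cite{HHMX}. The Main Theorem brings the upper bound down to a
single exponential and raises the lower bound to meet it.

\smallskip
We now describe the two proofs, which are independent.

Existence requires no cohomology. We realize $X$ as a linear section of a
Fano hypersurface. The jet schemes of the cone over the latter are
irreducible complete intersections, an easy case of a theorem of
Musta\c{t}\u{a}~\cite{Mus}, so their Hilbert series is known. Comparing
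Hilbert series at real points, as in the Golod--Shafarevich method~\cite{GS},
gives in Section~\ref{S3} the following criterion.

\begin{Theorem}\label{criterion}
Suppose that for some real number $u\geqslant1$:
\begin{equation}\label{crit}
\prod_{s=1}^{\kappa}\frac{1+u/s}{\big(1+u/(ds)\big)^{n+2}}
\;>\;\big(\mathrm e\,u\,(2+\log\kappa)\big)^{n+1}.
\end{equation}
Then every smooth hypersurface $X\subset\P^{n+1}$ of degree $d\geqslant n+3$
carries, for some $m\geqslant1$, a nonzero section of
$\E{\kappa,m}T_X^*\otimes\Oc_X(-1)$ that is invariant under
reparametrization.
\end{Theorem}

For vanishing, we let $X$ acquire a singular point of multiplicity close to
$n$. A jet differential then has an order $b$ at this point and an order
$\mu$ along the constant jets. Informally, these satisfy:
\[
\mu\;\lesssim\;b\,\frac{\log\kappa}{\log n}
\qquad\text{and}\qquad
b\;\lesssim\;\frac{\delta}{n}\,\mu,
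\]
which forces $\log\kappa\gtrsim\frac n\delta\log n$. The first inequality is a
zero estimate on the weighted tangent cone (Theorem~\ref{zero}). Its proof
deforms a system of weights on the jet variables, and controls the variation
by sliding the base point along free rational curves. The second inequality
(Theorem~\ref{global}) comes from the tensor product theorem for slopes with
respect to movable classes~\cite{CP,GKP}.

Two singularities are needed. The first is very nearly Calabi--Yau. It gives
the sharp exponent, but it loses control of the derivatives of order at most
$n+1$. The second has a tangent cone covered by lines, and it shows that
these derivatives contribute little.

\section{\bf Jet tensors and their specializations}\label{S2}

\subsection{Orders of vanishing}
Let $V$ be a smooth irreducible variety and $J_\kappa V$ its space of
$\kappa$-jets of curves. For a function $g$ on $V$, we write $g_s$ for the
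coefficient of $t^s$ in the expansion of $g$ along a jet. A {\sl jet tensor}
of order $\kappa$, weight $m$ and {\sl valence} $\ell$ is a global section
$Q$ of:
\[
\E{\kappa,m}T_V^*\otimes(T_V^*)^{\otimes\ell}.
\]
In \'etale coordinates $x_i$, it is a polynomial with tensor coefficients in
the variables $x_{i,s}$, $1\leqslant s\leqslant\kappa$. It is homogeneous of
weight $m$ when $x_{i,s}$ has weight $s$.

Fix an integer $e\geqslant1$ and give $x_{i,s}$ the value $\min(s/e,1)$. For
$Q\neq0$, let $\nu_e(Q)$ be the least value of a monomial of $Q$, and set:
\[
\mu(Q):=\ell+\nu_1(Q).
\]
Under a change of coordinates, $x_{i,s}$ becomes a linear form in the
$x_{j,s}$, plus products of at least two variables whose second indices add
up to $s$. Such a product has value $s/e$ if $s\leqslant e$, and value $>1$
if $s>e$. Hence $\nu_e(Q)$ is independent of the coordinates.

\begin{Lemma}\label{trunc}
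From a nonzero jet tensor $Q$ of valence $\ell$ one obtains a nonzero jet
tensor $Q'$ of order $e$ and valence at most $\ell+\nu_e(Q)$, with
$\mu(Q')\geqslant\mu(Q)$. One also obtains a nonzero section $\sigma$ of
$(T_V^*)^{\otimes\mu(Q)}$, called a {\em symbol} of $Q$. In any coordinates,
the coefficients of $\sigma$ are constant multiples of coefficients of $Q$.
\end{Lemma}

\begin{proof}
By the transformation rule, the part of $Q$ of value $\nu_e(Q)$ is globally
defined, provided that each vector $(x_{i,s})_i$ with $s>e$ is regarded as a
tangent vector. Choose a nonzero component that is homogeneous in each of
these vectors, and polarize it to get $Q'$. Its total degree in these vectors
is at most $\nu_e(Q)$, and its monomials come from monomials of $Q$. For
$e=1$, polarizing also in $(x_{i,1})_i$ gives $\sigma$.
\end{proof}

\subsection{Passing to the limit}
Consider a smooth family over a smooth curve, with an irreducible fiber
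$V_0$, and a nonzero relative jet tensor defined off $V_0$. After
multiplication by a unique power of a local parameter, the tensor extends
across $V_0$ and has a nonzero restriction to $V_0$. This {\sl limit} involves
no new monomials, so $\nu_e$ and $\mu$ can only increase.

\begin{Lemma}\label{spec}
Let $f_0,f_1$ be forms of degree $d$ with coefficients in a countable field
$\Bbbk\subset\C$, with $f_0$ irreducible over $\C$. Let $\lambda\in\C$ be
transcendental over $\Bbbk$. If the smooth locus of $\{f_0+\lambda f_1=0\}$
carries a jet tensor $Q\neq0$, then the smooth locus of $\{f_0=0\}$ carries a
jet tensor $Q_0\neq0$ of the same order, weight and valence, with
$\mu(Q_0)\geqslant\mu(Q)$.
\end{Lemma}

\begin{proof}
A lower bound on $\mu$ is a linear condition defined over $\Bbbk(\lambda)$.
By flat base change, a nonzero jet tensor satisfying it exists over
$\Bbbk(\lambda)$. It spreads out over an open subset of the pencil, and we
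take its limit at $\lambda=0$.
\end{proof}

\section{\bf Hilbert series and existence of jet differentials}\label{S3}

Let $F(z_0,\dots,z_{n+1})$ define $X$, and let
$\widehat X\subset\C^{n+2}\setminus\{0\}$ be the punctured cone over $X$. The
algebra of regular functions on $J_\kappa\widehat X$ is bigraded:
\[
\Rc=\bigoplus_{b\in\Z,\;m\geqslant0}\Rc_{b,m},
\]
the variable $z_{i,s}$ having degree $1$ and weight $s$. For real
$x,q\in(0,1)$, put:
\[
H(x,q):=\sum_{b,m}\dim\Rc_{b,m}\;x^b\,q^m\in[0,\infty].
\]
Our aim is to show that negative degrees $b$ occur.

\subsection{Two bounds on the Hilbert series}

\begin{Lemma}\label{upper}
If $q\,x^{2-d}<1$, then:
\[
H(x,q)\leqslant\frac{1-x^d}{(1-x)^{n+2}}\prod_{s=1}^\kappa\frac1{(1-q^sx^{2-d})^{n+1}}.
\]
\end{Lemma}

\begin{proof}
Filter $\Rc$ by $\nu_1$. The lowest part of an element is a polynomial
function of $\kappa$ tangent vectors $\xi_1,\dots,\xi_\kappa$ of
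$\widehat X$. The $n+1$ vector fields
$V_i=\partial_0F\,\partial_i-\partial_iF\,\partial_0$ have degree $d-2$ and
generically form a basis of the tangent bundle. Substitute
$\xi_s=\sum_i\lambda_{i,s}V_i$. For an element of degree $b$, the coefficient
of a monomial $\lambda^\gamma$ is a regular function on $\widehat X$ of degree
$b+(d-2)|\gamma|$, and these coefficients determine the lowest part. Since
$\Oc(\widehat X)=\C[z]/(F)$, summing over $b$ and $\gamma$ gives the bound.
\end{proof}

\begin{Lemma}\label{lower}
For all $x,q\in(0,1)$:
\[
H(x,q)\geqslant\prod_{s=0}^\kappa\frac{1-q^sx^d}{(1-q^sx)^{n+2}}.
\]
\end{Lemma}

\begin{proof}
Adjoin $\delta+1$ variables $v_j$ and consider the cone
$\widetilde X=\{F(z)+\sum v_j^d=0\}\subset\C^{d+1}$, whose only singular point
is $0$. Its jet scheme $J_\kappa\widetilde X$ is defined by $\kappa+1$
equations in $(\kappa+1)(d+1)$ variables, so every component has dimension at
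least $(\kappa+1)d$.

We check by induction on $\kappa$ that the jets based at $0$ form a set of
smaller dimension. For $\kappa<d$, this set has dimension
$\kappa(d+1)<(\kappa+1)d$. For $\kappa\geqslant d$, it is
$J_{\kappa-d}\widetilde X\times\C^{(d-1)(d+1)}$, of dimension $(\kappa+1)d-1$.
Thus $J_\kappa\widetilde X$ is an irreducible and generically smooth complete
intersection. Its coordinate ring $\widetilde\Rc$ is therefore a domain, with
Hilbert series:
\[
\prod_{s=0}^\kappa\frac{1-q^sx^d}{(1-q^sx)^{d+1}}.
\]

In the smooth variety $J_\kappa(\widetilde X\setminus0)$, the functions
$v_{j,s}$ define $J_\kappa\widehat X$ and form a basis of its conormal bundle.
Filter $\widetilde\Rc$ by the order of vanishing along $J_\kappa\widehat X$.
The filtration is separated, and the associated graded ring embeds in the
polynomial ring $\Rc[v_{j,s}]$, compatibly with the bigrading. So the series
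above is at most $H(x,q)\prod_{s=0}^\kappa(1-q^sx)^{-\delta-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{criterion}}
Suppose that $\Rc_{b,m}=0$ for all $b<0$. Then $H(x,q)$ is nondecreasing in
$x$. Put $u_1=1/(2+\log\kappa)<u$. Apply Lemma~\ref{lower} at $x=q^{u/d}$ and
Lemma~\ref{upper} at $x=q^{u_1/d}$. As $q\to1$, both bounds have a pole of
order $(\kappa+1)(n+1)$, and comparing the leading coefficients gives:
\[
\prod_{s=1}^{\kappa}\frac{1+u/s}{\big(1+u/(ds)\big)^{n+2}}
\leqslant\Big(\frac u{u_1}\prod_{s=1}^\kappa\frac1{1-u_1/s}\Big)^{n+1}.
\]
The logarithm of the inner product is at most
$\frac{u_1}{1-u_1}(1+\log\kappa)=1$. This contradicts~\eqref{crit}, so
$\Rc_{b,m_1}\neq0$ for some $b<0$ and some $m_1$.

Multiplication of jets by series $1+O(t)$ and reparametrizations $t+O(t^2)$
together generate a unipotent group. It acts on the finite-dimensional space
$\bigoplus_{m\leqslant m_1}\Rc_{b,m}$, so it fixes a nonzero vector. The fixed
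space is stable under dilations of $t$, so we may take this vector
homogeneous of some weight $m$. Now $J_\kappa\widehat X\to J_\kappa X$ is a
principal bundle under the units of $\C[t]/(t^{\kappa+1})$. Our vector is
therefore a section of $\E{\kappa,m}T_X^*\otimes\Oc_X(b)$, invariant under
reparametrization. As $b<0$, we have $m\geqslant1$. Multiplying by a nonzero
section of $\Oc_X(-b-1)$ ends the proof. \qed

\subsection{Proof of the first part of the Main Theorem}
Put $h=\lceil(n+1)\log d/\delta\rceil$, $u=dh$ and
$\kappa=\lceil150\,h\,d^{d/\delta}\rceil$. We use $(dh)!\leqslant d^{dh}h!^d$,
$h!\leqslant h^h$ and $\kappa\geqslant150\,hd$. The left side of~\eqref{crit}
equals:
\[
\binom{\kappa+dh}{dh}\binom{\kappa+h}{h}^{-n-2}
\geqslant\Big(\frac{\kappa^\delta}{d^dh^\delta}\Big)^h\Big(1+\frac h\kappa\Big)^{-(n+2)h}
\geqslant150^{\delta h}\,\mathrm e^{-h/150}.
\]
This is at least $\mathrm e^{5\delta h}\geqslant d^{5(n+1)}$. On the other
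hand, $d\geqslant5$ gives $h\leqslant d\log d$ and
$2+\log\kappa\leqslant3d\log d$, so that:
\[
\mathrm e\,u\,(2+\log\kappa)\leqslant3\mathrm e\,d^3(\log d)^2<d^5.
\]
Thus~\eqref{crit} holds. For fixed $u$ and $\kappa$, its left side increases
with $d$, so it holds in all larger degrees too. Theorem~\ref{criterion}
provides a nonzero invariant section $P$ of some weight $m_0$, and $P$ remains
a section for every larger order.

To count sections, choose affine coordinates $x_1,\dots,x_n$ that are
algebraically independent on $X$. Consider the monomials of weight $m'$ in the
$x_{i,s}$, $0\leqslant s\leqslant\kappa$, that have degree at most $m'$ in the
$x_{i,0}$. They are independent sections of
$\E{\kappa,m'}T_X^*\otimes\Oc_X(3m')$, and their number is at least a positive
constant times $m'^{\,(\kappa+1)n-1}$. Given $m\gg1$, take
$j=\lceil4m/(4m_0+1)\rceil$ and $m'=m-jm_0$. Then
$m/(4m_0+1)-m_0\leqslant m'\leqslant j/4$. Multiplying the monomials by $P^j$
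gives the required number of sections of weight $m$ and negative twist. \qed

\smallskip
The upper bound in~\eqref{twosided} follows. Indeed, for $d\leqslant2n+4$:
\[
d^{d/\delta}=d\cdot n^{\frac{n+2}\delta}\Big(1+\frac{\delta+2}n\Big)^{\frac{n+2}{\delta}}
\leqslant\mathrm e^6\,d\;n^{\frac n\delta+2},
\]
and for larger $d$ we use the order found in degree $2n+4$.

\section{\bf Polynomial curves on two cones}\label{S4}

\subsection{The two models}
From now on $n\geqslant20$ and $N:=n+1$. We consider two polynomials on $\C^N$
of the form:
\[
G=y_1^{D_1}+\dots+y_r^{D_r}.
\]
Each is homogeneous of degree $\Delta$ when $y_i$ is given degree $\alpha_i$.

\smallskip\noindent
{\sf Model I:} $r=N$, $D_1=D_2=N-2$ and $D_3=\dots=D_N=N$, with
$\Delta=\operatorname{lcm}(N-2,N)$ and $\alpha_i=\Delta/D_i$.

\noindent
{\sf Model II:} $r=n$, all $D_i$ equal to $\Delta=n-2$, and
$\alpha_1=\dots=\alpha_N=1$.

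\smallskip
In both models the $\alpha_i$ are coprime. We put:
\[
A:=\min\alpha_i,\qquad\alpha:=\max\alpha_i,\qquad
D:=\min D_i=\Delta/\alpha,\qquad\iota:=\textstyle\sum_i\alpha_i-\Delta.
\]
Note that $\alpha\leqslant N$. For all positive integers $u_1,\dots,u_r$:
\begin{equation}\label{terminal}
u_1+\dots+u_r-\min_iD_iu_i\geqslant2.
\end{equation}
This is clear in Model II. In Model I, let $u'=\min(u_1,u_2)$ and
$u''=\min_{i\geqslant3}u_i$. The sum is at least $2u'+(N-2)u''$. This is at
least $Nu''+2$ if $u'>u''$, and at least $(N-2)u'+2$ otherwise.

Let $Y=\{G=0\}$. Its smooth locus $Y^\circ$ is the complement of
$\{y_1=\dots=y_r=0\}$. Let $K$ be the localization of $\C[Y]$ at all nonzero
homogeneous elements, and $\Omega_K$ its module of differentials. The symbols
$y_{i,s}$ and $dy_i$ have degree $\alpha_i$.

\subsection{Free curves}
For $h\geqslant1$, let $\mathcal P_h$ be the space of polynomial maps
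$\zeta(t)=\big(\sum_sy_{i,s}t^s\big)_i$ with $\deg\zeta_i\leqslant\alpha_ih$.
We view $\zeta_i$ as a section of $\Oc_{\P^1}(\alpha_ih)$. The condition
$G(\zeta)=0$ defines a subscheme:
\[
M_h=\{G_0=G_1=\dots=G_{\Delta h}=0\}\subset\mathcal P_h.
\]
The group ${\sf SL}_2$ acts on $M_h$ and preserves each component. A
component is {\sl dominant} if $\zeta\mapsto\zeta(0)$ maps it dominantly to
$Y$.

Call $\zeta\in M_h$ {\sl free} if $\zeta_1,\dots,\zeta_r$ have no common zero
on $\P^1$ and the rank $n$ bundle:
\[
\mathcal T_\zeta:=\ker\Big(dG(\zeta)\colon\bigoplus_i\Oc(\alpha_ih)\to\Oc(\Delta h)\Big)
\]
is globally generated. This condition is ${\sf SL}_2$-invariant. It implies
$H^1(\mathcal T_\zeta(-1))=0$, so that:
\begin{equation}\label{submersion}
\big(\zeta(0),G_1,\dots,G_{\Delta h}\big)\colon\mathcal P_h\to\C^N\times\C^{\Delta h}
\ \text{ is a submersion at free points.}
\end{equation}
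Write $K[\zeta]$ for the polynomial ring over $K$ in the $y_{i,s}$ with
$1\leqslant s\leqslant\alpha_ih$. The next lemma adapts the usual argument
that a rational curve through a very general point is free~\cite[II.3]{Kol}.

\begin{Lemma}\label{free}
The general point of every dominant component of $M_h$ is free. The ring
$K[\zeta]/(G_1,\dots,G_{\Delta h})$ is reduced.
\end{Lemma}

\begin{proof}
Let $M$ be a dominant component, with its reduced structure. Counting
equations gives $\dim M\geqslant\iota h+n$. For general $\zeta\in M$, no
$\zeta_i$ is identically zero. Let $t_1,\dots,t_j$ be the common zeros of
$\zeta_1,\dots,\zeta_r$. By ${\sf SL}_2$-invariance they are finite. Near a
general $\zeta$, they vary holomorphically and the orders
$u_{i\nu}=\operatorname{ord}_{t_\nu}\zeta_i$ are constant.

Let $\mathcal K$ be the sheaf of sections of $\ker dG(\zeta)$ whose $i$-th
component vanishes to order at least $u_{i\nu}$ at $t_\nu$, for all
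$i\leqslant r$ and all $\nu$. Sections of $\bigoplus\Oc(\alpha_ih)$ with these
vanishing orders are mapped by $dG(\zeta)$ onto the subsheaf of
$\Oc(\Delta h)$ vanishing to order $\min_iD_iu_{i\nu}$ at each $t_\nu$.
By~\eqref{terminal}, $\deg\mathcal K\leqslant\iota h-2j$.

Enlarge $\mathcal K$ to $\mathcal K'$ by adjoining the derivative $\zeta'$
near each $t_\nu$. Since $(t-t_\nu)\zeta'$ lies in $\mathcal K$ near $t_\nu$,
we have $\deg\mathcal K'\leqslant\iota h-j$. Differentiating the factorization
$\zeta_i=(t-t_\nu)^{u_{i\nu}}g_i$ along $M$ shows that every tangent vector to
$M$ at $\zeta$ is a section of $\mathcal K'$. By generic smoothness, the
values of these sections at $t=0$ span $T_{\zeta(0)}Y$. So the rank $n$ bundle
$\mathcal K'$ on $\P^1$ is generically generated, hence globally generated.
Therefore:
\[
\iota h+n\leqslant\dim M\leqslant h^0(\mathcal K')\leqslant n+\iota h-j.
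\]
Thus $j=0$, $\mathcal K'=\mathcal T_\zeta$, and $\zeta$ is free.

The minimal primes of the ring in the statement correspond to the dominant
components. By~\eqref{submersion}, it is a generically reduced complete
intersection in the regular ring $K[\zeta]$, so it is reduced.
\end{proof}

\subsection{Sliding the base point}
Let $1\leqslant e\leqslant\Delta h$ and
$Z=\{G_0=\dots=G_e=0\}\subset\mathcal P_h$. By~\eqref{submersion}, $Z$ is
smooth over $Y^\circ$ near each free point of $M_h$. An element of:
\[
K[\zeta]/(G_1,\dots,G_e)\otimes_K\Omega_K^{\otimes\ell}
\]
thus defines, near each free point, a rational section on $Z$ of the
pull-back of $(T_{Y^\circ}^*)^{\otimes\ell}$.

\begin{Lemma}\label{slide}
Let $c$ be a nonzero such element, homogeneous of weight $m$ and degree $b$.
If $c$ is regular at every free point, then $m\leqslant hb$.
\end{Lemma}

\begin{proof}
Let $\mathfrak a=(G_{e+1},\dots,G_{\Delta h})$. Its generators have positive
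weight, so there is a largest $j$ such that $c$ can be written
$\sum_{|\gamma|=j}G^\gamma c_\gamma$, where $G^\gamma$ is a monomial in these
generators. We take the $c_\gamma$ bihomogeneous. Some $c_\gamma$ is nonzero
modulo $\mathfrak a$, so by Lemma~\ref{free} it is nonzero on a dominant
component $M$.

At a free point of $M$, the functions $G_{e+1},\dots,G_{\Delta h}$ are part of
a coordinate system on $Z$ and define $M$. So $c_\gamma|_M$ is a Taylor
coefficient of $c$, and it is regular on the free locus of $M$. Each $G_s$ has
degree $\Delta$ and weight $s\leqslant h\Delta$. It therefore suffices to
prove $m'\leqslant hb'$ for the weight $m'$ and the degree $b'$ of $c_\gamma$.

Write $c_\gamma=\widetilde c/g$, where $g\in\C[Y]$ is nonzero and homogeneous,
and $\widetilde c$ is a polynomial tensor of weight $m'$ and degree
$b'+\deg g$. Take $\zeta\in M$ general. By ${\sf SL}_2$-invariance, $g$ does
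not vanish at the vector of leading coefficients $(y_{i,\alpha_ih})_i$. Since
$\zeta$ is free, there are $\eta_1,\dots,\eta_\ell\in H^0(\mathcal T_\zeta)$
such that the function:
\[
\phi(\tau):=c_\gamma\big(\zeta(\tau+\cdot)\big)\big(\eta_1(\tau),\dots,\eta_\ell(\tau)\big)
\]
is nonzero at $\tau=0$. All the translates $\zeta(\tau+\cdot)$ are free points
of $M$, so $\phi$ is a polynomial in $\tau$.

The coordinate $y_{i,s}$ of $\zeta(\tau+\cdot)$ has degree at most
$\alpha_ih-s$ in $\tau$. The $i$-th component of each $\eta_\nu$ has degree at
most $\alpha_ih$. Hence the numerator of $\phi$ has degree at most
$h(b'+\deg g)-m'$, while its denominator $g(\zeta(\tau))$ has degree exactly
$h\deg g$. We conclude that $0\leqslant\deg\phi\leqslant hb'-m'$.
\end{proof}

\section{\bf A zero estimate for jet tensors}\label{S5}

\begin{Theorem}\label{zero}
In either model, let $Q$ be a nonzero jet tensor on $Y^\circ$ of order
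$\kappa\geqslant\alpha$ and of any weight and valence, homogeneous of degree
$b$. Then:
\[
\nu_\alpha(Q)\leqslant\frac bA\Big(3+\frac{\log(\kappa/\alpha)}{\log D}\Big).
\]
\end{Theorem}

The proof occupies this section. Let $m$ be the weight of $Q$ and $\ell$ its
valence.

\subsection{A path of valuations}
For $\alpha\leqslant x\leqslant\kappa+1$, we give each variable $y_{i,s}$,
$1\leqslant s\leqslant\kappa$, a value $w_{i,s}(x)$. If $s\leqslant\alpha_i$,
put $w_{i,s}(x)=s/x$. Otherwise let $j=\lceil s/\alpha_i\rceil\geqslant2$ and
$x_{i,s}=\Delta(j-1)$, so that:
\begin{equation}\label{ratio}
x_{i,s}/s\geqslant D\,(j-1)/j>1.
\end{equation}
Put $w_{i,s}(x)=1$ for $x\leqslant s$ and $w_{i,s}(x)=s/x$ for
$x\geqslant x_{i,s}$. In between, let $w_{i,s}$ be affine in $\log x$. As $s/x$
is strictly convex in $\log x$, we have $w_{i,s}(x)>s/x$ for $s<x<x_{i,s}$. In
all cases:
\begin{equation}\label{wmin}
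w_{i,s}(x)\geqslant\min(s/x,1).
\end{equation}

For nonintegral $x$, set $h=\lceil x/\Delta\rceil$ and $e=\lfloor x\rfloor$.
Then $\alpha h\leqslant e\leqslant\Delta h$, and the variables are of three
kinds:
\begin{itemize}
\item {\sl low}, if $s\leqslant\alpha_ih$, with value $s/x$;
\item {\sl middle}, if $\alpha_ih<s\leqslant e$, with value in $(s/x,1)$;
\item {\sl high}, if $s>e$, with value $1$.
\end{itemize}
The low variables are those of $K[\zeta]$. For a middle variable we have
$j\geqslant h+1$, so~\eqref{ratio} gives:
\begin{equation}\label{speed}
0\leqslant-x\,w_{i,s}'(x)\leqslant\tau_h:=\frac1{\log\big(Dh/(h+1)\big)}.
\end{equation}

Elements of $K$ have value $0$. By~\eqref{wmin}, the part of least value of
$G_s$ is:
\[
G_s^\flat=G_s(\zeta)\quad(s\leqslant e),\qquad\qquad
G_s^\flat=\textstyle\sum_i\partial_iG(y_0)\,y_{i,s}\quad(s>e).
\]
Indeed, for $s\leqslant e$ every monomial has value $\geqslant s/x$, with
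equality exactly when all its variables are low. For $s>e$, the nonlinear
monomials have value $>1$.

A {\sl representative} of $Q$ is an element of
$K[y_{i,s}]\otimes_K\Omega_K^{\otimes\ell}$, of weight $m$ and degree $b$,
whose class modulo $G_1,\dots,G_\kappa$ is $Q$. Define:
\[
\psi(x):=\max_{\text{representatives}}\ \min_{\text{monomials}}\ (\text{value of the monomial}).
\]
There are finitely many monomials of weight $m$, so the maximum is attained
and $\psi$ is continuous. The expression of $Q$ in the coordinates
$y_2,\dots,y_N$ is a representative. Hence~\eqref{wmin} gives:
\begin{equation}\label{end}
\nu_\alpha(Q)\leqslant\psi(\alpha).
\end{equation}

\subsection{The leading monomials}

\begin{Lemma}\label{key}
For nonintegral $x$, there is a monomial of weight $m$ and value $\psi(x)$
whose weight $m_0$ in the low variables and whose number $m_1$ of middle
factors satisfy:
\[
m_0/h+A\,m_1\leqslant b.
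\]
\end{Lemma}

\begin{proof}
Choose a representative attaining $\psi(x)$, and let $Q^\flat$ be its part of
least value. If $Q^\flat$ were a combination of the $G_s^\flat$, we could take
homogeneous coefficients and subtract the same combination of the $G_s$. This
would raise the least value. So $Q^\flat$ is nonzero modulo the $G_s^\flat$.

We claim that $Q^\flat$ is regular on the scheme $\{G_s^\flat=0\}$ at every
point whose low part $\zeta$ is free. Choose positive integers $w^*_{i,s}$
that induce the same equalities and inequalities as the $w_{i,s}(x)$ among
monomials of weight $\leqslant\max(m,\kappa)$. This is possible because the
conditions are finitely many and have rational coefficients. Substitute
$\epsilon^{w^*_{i,s}}y_{i,s}$ for $y_{i,s}$ in each $G_s$, and divide by the
largest possible power of $\epsilon$. The resulting equations define a scheme:
\[
\mathcal J\subset\C_\epsilon\times Y^\circ\times\C^{N\kappa}.
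\]
Its fibers over $\epsilon\neq0$ are isomorphic to $J_\kappa Y^\circ$, and its
fiber over $0$ is $\{G_s^\flat=0\}$. By~\eqref{submersion}, $\mathcal J$ is
smooth over $\C\times Y^\circ$ at the points in question.

Apply the same substitution and division to the representative. The result is
regular where $\epsilon\neq0$, because $Q$ is regular. It also becomes regular
everywhere after multiplication by a common denominator
$g\in\C[Y]\setminus\{0\}$. At our points, $\epsilon$ and $g$ have no common
factor, by smoothness. So the result is regular there, and its restriction to
$\epsilon=0$ is $Q^\flat$. This proves the claim.

Modulo the $G_s^\flat$, the low variables are coordinates on $Z$, the middle
variables are unconstrained, and the high variables are tangent vectors to
$Y$. Choose a monomial in the middle variables, and a degree in each high
vector, for which the corresponding coefficient of $Q^\flat$ is nonzero.
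Polarize this coefficient in the high vectors. We obtain an element $c$ as in
Lemma~\ref{slide}, regular at the free points. It has some weight $m_0$, and
its degree is at most $b-Am_1$, where $m_1$ is the number of factors of the
chosen monomial. Lemma~\ref{slide} gives $m_0\leqslant h(b-Am_1)$. Any
monomial of $Q^\flat$ contributing to $c$ is as required.
\end{proof}

\subsection{Integration along the path}
Lemma~\ref{key} shows in particular that $b\geqslant0$. For
$\kappa<x<\kappa+1$ there are no high variables, and $h/x\leqslant1/A$. So
$\psi(x)\leqslant m_0/x+m_1\leqslant b/A$, and by continuity
$\psi(\kappa)\leqslant b/A$.

Between two consecutive integers, the value of a monomial is a linear
combination of $1$, $1/x$ and $\log x$. Two such functions either coincide or
meet finitely often. So, outside a finite set of $x$, the function $\psi$
agrees near $x$ with the value of the monomial of Lemma~\ref{key}.
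By~\eqref{speed}:
\[
-x\,\psi'(x)\leqslant m_0/x+\tau_h\,m_1.
\]
For $h\geqslant2$ we have
$h/x\leqslant2/\Delta\leqslant2/(AD)\leqslant\tau_h/A$, so the right side is at
most $\tau_hb/A$. For $h=1$ it is at most $b/x+\tau_1b/A$. Since
$\int_\alpha^\infty dx/x^2\leqslant1/A$, integration gives:
\[
\psi(\alpha)\leqslant\frac bA\Big(2+\int_\alpha^\kappa\tau_{\lceil x/\Delta\rceil}\,\frac{dx}x\Big).
\]
Finally:
\[
\tau_h\leqslant\frac1{\log D}+\frac{\log(1+1/h)}{\log D\,\log(D/2)}.
\]
The range $h=1$ has measure at most $\log D$ for $dx/x$, and the range of each
$h\geqslant2$ has measure at most $1/(h-1)$. As $D\geqslant18$, the second
term contributes at most:
\[
\frac{\log2\,\log D+\sum_{h\geqslant2}\frac1{h(h-1)}}{\log D\,\log(D/2)}\leqslant1.
\]
With~\eqref{end}, this proves Theorem~\ref{zero}. \qed

\section{\bf Tensors on two singular hypersurfaces}\label{S6}

\subsection{Order at the singular point}
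Let $X_0\subset\P^{n+1}$ be an integral hypersurface with affine equation
$f=G+(\text{terms of weighted degree}>\Delta)$. The maps
$y\mapsto\epsilon\cdot y=(\epsilon^{\alpha_i}y_i)_i$ define a family:
\[
\{\epsilon^{-\Delta}f(\epsilon\cdot y)=0\}\subset\C^N\times\C_\epsilon
\]
with central fiber $Y$. Let $Q$ be a nonzero jet tensor on $X_0^{\rm reg}$.
Its pull-back to the smooth part of this family has the form:
\[
\epsilon^{b(Q)}\big(Q_\infty+O(\epsilon)\big),
\]
where $Q_\infty$ is a nonzero jet tensor on $Y^\circ$, homogeneous of degree
$b(Q)$. Section~\ref{S2} gives:
\begin{equation}\label{limits}
\nu_e(Q)\leqslant\nu_e(Q_\infty),\qquad
b(Q)\leqslant b(\sigma)\ \text{ for any symbol $\sigma$ of $Q$.}
\end{equation}
The definition of $b$ applies equally to rational functions and rational
tensors. On functions, it is a discrete valuation centered at the origin. It
has value group $\Z$ and is divisorial, since its residue field is the field
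of rational functions of degree $0$ on $Y$. In the coordinates
$y_2,\dots,y_N$, we have:
\[
b\Big(\sum_Ig_I\,dy_{i_1}\otimes\dots\otimes dy_{i_\ell}\Big)
=\min_I\big(b(g_I)+\alpha_{i_1}+\dots+\alpha_{i_\ell}\big).
\]

In each model we now take:
\[
f=\sum_{i\leqslant r}\big(y_i^{D_i}+c_i\,y_i^d\big),
\]
with positive integers $c_i$. At a critical point, $f$ equals
$\sum_{i\leqslant r}(1-D_i/d)\,y_i^{D_i}$. Each nonzero term has a modulus that
depends only on $i$ and tends to $0$ as $c_i\to\infty$. We choose the $c_i$ so
that each of these moduli is more than twice the next. Then $f$ is nonzero at
every critical point with $(y_1,\dots,y_r)\neq0$.

Call the resulting projective hypersurfaces $X_{\rm I}$ and $X_{\rm II}$. The
singular locus of $X_{\rm I}$ is the origin, and that of $X_{\rm II}$ is a
line. Let $\rho$ be its codimension, so $\rho=n$ or $\rho=n-1$ respectively.
In both models, the singular loci of $Y$ and of the affine cone over $X_0$
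also have codimension $\rho$.

\begin{Theorem}\label{global}
There is an absolute constant ${\sf C}_1$ with the following property. Assume
$\delta\leqslant n/4$, and let $\sigma$ be a nonzero section of
$(T^*)^{\otimes\mu}$ on the smooth locus of $X_{\rm I}$ or of $X_{\rm II}$.
Then:
\[
\frac{b(\sigma)}A\leqslant\frac\delta n\Big(1+{\sf C}_1\frac\delta n\Big)\mu
\quad\text{on }X_{\rm I},\qquad\qquad
b(\sigma)\leqslant{\sf C}_1\frac\delta n\,\mu\quad\text{on }X_{\rm II}.
\]
\end{Theorem}

\subsection{Twisted differential forms}
Let $X_0$ be $X_{\rm I}$ or $X_{\rm II}$. It is projectively normal, so
sections of $\Oc(a)$ on $X_0^{\rm reg}$ are given by polynomials of degree
$\leqslant a$. We always trivialize $\Oc(a)$ on the affine chart in this way.
Put $\theta_0:=\alpha^2d/\Delta\geqslant\alpha$.

\begin{Lemma}\label{scalar}
A polynomial $g$ of degree $\leqslant a$ that is nonzero on $X_0$ satisfies
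$b(g)\leqslant\theta_0a$.
\end{Lemma}

\begin{proof}
Subtract multiples of $f$ from $g$ until its lowest weighted part is not
divisible by $G$. That part then has degree $b(g)$. Now substitute
$y_i=u_i^{\alpha_i}$ and restrict to a general plane through the origin. The
polynomials $f$ and $g$ define plane curves without a common component, of
degrees at most $\alpha d$ and $\alpha a$. Their intersection number at the
origin is at least $\Delta\,b(g)$, so B\'ezout's theorem gives the claim.
\end{proof}

\begin{Lemma}\label{forms}
Let $\omega$ be a nonzero section of $\Lambda^pT^*\otimes\Oc(a)$ on
$X_0^{\rm reg}$, where $1\leqslant p\leqslant n$.
\begin{itemize}
\item[\bf(i)] One has $a+d>0$ and $b(\omega)\leqslant\theta_0(a+d)-\Delta$.
\item[\bf(ii)] If $p\leqslant\rho-2$ and $a<D$, then $a\geqslant0$ and
$b(\omega)\leqslant\alpha a$.
\item[\bf(iii)] On $X_{\rm I}$, if $p=n-1$, then $a\geqslant D-\delta-2$.
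\item[\bf(iv)] If $p=n$, then $a+\delta\geqslant0$ and
$b(\omega)\leqslant\theta_0(a+\delta)+\iota$.
\end{itemize}
\end{Lemma}

\begin{proof}
{\bf(i)} The form $\omega\wedge df=\sum g_I\,dy_I$ is a nonzero section of
$\Lambda^{p+1}T^*_{\P^{n+1}}\otimes\Oc(a+d)$ over $X_0^{\rm reg}$. So the $g_I$
are polynomials of degree $\leqslant a+d-p-1$. For $g_I\neq0$,
Lemma~\ref{scalar} gives:
\[
b(\omega)+\Delta\leqslant b(g_I)+\alpha(p+1)\leqslant\theta_0(a+d).
\]

{\bf(ii)} Let $\widehat f$ be the homogenization of $f$. On the affine cone
over $X_0$, the partial derivatives of $\widehat f$ generate an ideal of depth
$\rho$. The Koszul complex of exterior multiplication by $d\widehat f$ is
therefore exact in degrees $<\rho$ \cite[Theorem~17.4]{Eis}. The same holds
for $dG$ on $Y$.

Pull $\omega$ back to the cone. Then $\omega\wedge d\widehat f$ is a cocycle of
degree $p+1<\rho$, so it equals $\eta\wedge d\widehat f$ for a homogeneous
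polynomial form $\eta$. Hence $\omega$ is the restriction of a polynomial form
of total degree $\leqslant a$ in the $y_i$ and $dy_i$. The lowest weighted part
of this form has degree $\leqslant\alpha a<\Delta$. It therefore does not
belong to the ideal generated by $G$ and $dG$. By exactness on $Y$, it is
nonzero on $Y^\circ$, and its degree is $b(\omega)$.

{\bf(iii)} Here $\omega$ corresponds to a section of $T\otimes\Oc(a+\delta)$.
Evaluating it on the $dy_i$ gives polynomials $V_i$ of degree
$\leqslant a+\delta+2$, not all zero, with:
\[
\textstyle\sum_iV_i\,\partial_if=g\,f,\qquad\deg g\leqslant a+\delta+1.
\]
Suppose that $a+\delta+2<D$, so that $\deg g<D-1$. Let $\xi_i$ be a nonzero
root of the one-variable polynomial $\partial_if$. Consider the point where
$y_i=\xi_i$ and the other coordinates vanish. There $f\neq0$, and the Jacobian
ideal of $f$ is locally generated by $y_i-\xi_i$ and the $y_j^{D_j-1}$,
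$j\neq i$. So $g$ lies in this local ideal, and its low degree forces
$y_i-\xi_i$ to divide $g$. This holds for all $N$ indices and $\deg g<N$, so
$g=0$. The top-degree parts of the $V_i$ now give a nontrivial relation of
degree $<d-1$ among the $y_i^{d-1}$, which is impossible.

{\bf(iv)} We have $\omega=g\,dy_2\wedge\dots\wedge dy_N/\partial_1f$ with
$\deg g\leqslant a+\delta$. Hence $b(\omega)=b(g)+\iota$.
\end{proof}

Assume $\delta\leqslant n/4$, so that $D-\delta-2\geqslant n/2$, and put:
\[
\theta:=\theta_0+\frac{\theta_0d-\Delta}{D-\delta-2},\qquad
\beta:=\frac{\theta\delta+\iota}n\ \text{ in Model I},\qquad
\beta:=\frac{\theta d-\Delta}{n-2}\ \text{ in Model II}.
\]
We claim that every $\omega$ as in Lemma~\ref{forms} satisfies:
\begin{equation}\label{pforms}
b(\omega)\leqslant\theta a+p\beta.
\end{equation}
If $a\geqslant D-\delta-2$, this follows from (i). Otherwise (ii) settles the
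case $p\leqslant\rho-2$. The remaining values of $p$ are covered by (iii) and
(iv) in Model I, and by (i) in Model II, where they satisfy $p\geqslant n-2$.

In Model I, $\theta_0/A=Nd/(N-2)^2$, $\Delta/A=N$ and $\iota/A=4/(N-2)$. In
Model II, $\theta_0=d/(n-2)$. In both cases $\theta/A=1+O(\delta/n)$, with
absolute implied constants. Therefore:
\begin{equation}\label{beta}
\frac\beta A=\frac\delta n\Big(1+O\Big(\frac\delta n\Big)\Big)\ \text{ in Model I},
\qquad\beta=O\Big(\frac\delta n\Big)\ \text{ in Model II}.
\end{equation}

\subsection{From forms to tensors}
We use the following result of Greb, Kebekus and Peternell
\cite[Theorem~4.2]{GKP}, which extends~\cite{CP}. Let $W$ be a smooth complex
projective variety, and let $\Gamma$ be a real numerical curve class that is
nonnegative on effective divisors. For a nonzero torsion-free sheaf
$\mathcal F$, let $s(\mathcal F)$ be the supremum of
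$\Gamma\cdot c_1(\mathcal G)/\operatorname{rank}\mathcal G$ over its nonzero
subsheaves $\mathcal G$. Then:
\[
s\big((\mathcal F\otimes\mathcal F')^{**}\big)=s(\mathcal F)+s(\mathcal F').
\]

\begin{proof}[Proof of Theorem~\ref{global}]
Choose a resolution $W\to X_0$ that is an isomorphism over $X_0^{\rm reg}$ and
on which $b$ is the order along an exceptional divisor $E_0$. Let
$E_1,E_2,\dots$ be the other exceptional divisors, and $L$ the pull-back of the
hyperplane at infinity.

The homogeneous coordinate ring of $X_0$ is a hypersurface ring whose singular
locus has codimension $\geqslant4$. It is factorial by Grothendieck's theorem
\cite[XI, 3.14]{SGA2}. So $L$ and the $E_j$ form a basis of
$\operatorname{Pic}W$, and hence of the space of real numerical divisor
classes. Define $\Gamma$ by:
\[
\Gamma\cdot L=\theta,\qquad\Gamma\cdot E_0=1,\qquad\Gamma\cdot E_j=0\quad(j\geqslant1).
\]
The strict transform of the divisor of a section $g$ of $\Oc(a)$ has degree
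$\theta a-b(g)$, which is nonnegative by Lemma~\ref{scalar}. Thus $\Gamma$ is
nonnegative on effective divisors.

Let $\mathcal F$ be the reflexive sheaf of rational $1$-forms that are regular
along every prime divisor of $W$ other than $E_0$, and satisfy $b\geqslant0$
along $E_0$. Let $\mathcal G\subset\mathcal F$ have rank $p$ and determinant
$\Oc(-aL+\sum k_jE_j)$. This determinant provides a form $\omega$ as in
Lemma~\ref{forms}, with $b(\omega)\geqslant k_0$. By~\eqref{pforms}:
\[
\Gamma\cdot c_1(\mathcal G)=k_0-\theta a\leqslant p\beta.
\]
So $s(\mathcal F)\leqslant\beta$, and the reflexive $\mu$-th tensor power of
$\mathcal F$ has $s\leqslant\mu\beta$.

The tensor $\sigma$ generates in this tensor power an invertible subsheaf
$\Oc\big(b(\sigma)E_0+\sum_{j\geqslant1}k'_jE_j\big)$, for suitable integers
$k'_j$. Its degree is $b(\sigma)$. Hence $b(\sigma)\leqslant\mu\beta$,
and~\eqref{beta} concludes the proof.
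\end{proof}

\section{\bf Vanishing below the critical order}\label{S7}

We now prove the second part of the Main Theorem. The assertion is empty when
$n/\delta\leqslant{\sf C}$. So we may assume that $n/\delta$ exceeds any fixed
absolute constant. In particular $n\geqslant20$, $\delta\leqslant n/4$ and
$5{\sf C}_1\delta<n$. By semicontinuity, applied to each pair $(\kappa,m)$, it
suffices to treat a single smooth hypersurface.

\subsection{The test hypersurface}
Let $f_{\rm I}$ and $f_{\rm II}$ be the affine equations of Section~\ref{S6}.
The polynomial $f_{\rm II}$ involves only $y_1,\dots,y_n$. Let
$F(y_1,\dots,y_N)$ be its homogenization, with $y_N$ as the homogenizing
variable. The hypersurface $\{F=0\}\subset\P^{n+1}$ becomes $X_{\rm II}$ when
we exchange $y_N$ with the homogenizing coordinate of $\P^{n+1}$.

Choose algebraically independent $\lambda,\lambda'\in\C$, and set:
\[
X_\lambda:=\{f_{\rm I}+\lambda F=0\},\qquad
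X:=\Big\{f_{\rm I}+\lambda F+\lambda'\big(1+\textstyle\sum_iy_i^d\big)=0\Big\},
\]
both closed up in $\P^{n+1}$. Then $X_\lambda$ is integral because $X_{\rm I}$
is, and $X$ is smooth because the Fermat hypersurface is. The pencil
$X_\lambda$ specializes to $X_{\rm I}$ at $\lambda=0$ and to $X_{\rm II}$ at
$\lambda=\infty$. In Model I, all terms of $F$ have weighted degree at least
$Ad>\Delta$. So every finite member of the pencil has the cone $Y$ of Model I
at the origin.

Suppose that $X$ carries a nonzero jet differential of order $\kappa$ and
weight $m\geqslant1$. By Lemma~\ref{spec}, so does $X_\lambda^{\rm reg}$. Call
it $P$, and put $\mu:=\mu(P)\geqslant1$. In the rest of this section, $\alpha$
and $A$ are the constants of Model I.

\subsection{The derivatives of high order}
Let $\sigma$ be a symbol of $P$. In the proof of Lemma~\ref{spec}, we may
impose the additional linear condition $b\geqslant b(\sigma)$. This condition
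passes to the limit $\lambda=0$. Indeed, the two-parameter family:
\[
\{\epsilon^{-\Delta}(f_{\rm I}+\lambda F)(\epsilon\cdot y)=0\}
\]
is smooth along $\{\epsilon=0\}\times\C_\lambda\times Y^\circ$, and
divisibility by $\epsilon^{b(\sigma)}$ along this irreducible divisor survives
restriction to $\lambda=0$.

We thus get a nonzero tensor of valence $\mu$ on $X_{\rm I}^{\rm reg}$ whose
order is at least $b(\sigma)\geqslant b(P)$. Theorem~\ref{global} bounds this
order. Apply Theorem~\ref{zero} to $P_\infty$, regarded as a jet differential
of order $\max(\kappa,\alpha)$, and use~\eqref{limits}:
\begin{equation}\label{high}
\nu_\alpha(P)\leqslant\frac\delta n\Big(1+{\sf C}_1\frac\delta n\Big)
\Big(3+\frac{\log\kappa}{\log(n-1)}\Big)\mu.
\end{equation}

\subsection{The derivatives of low order}
Apply Lemma~\ref{trunc} to $P$ with $e=\alpha$, and then Lemma~\ref{spec} at
$\lambda=\infty$. This produces a nonzero jet tensor $Q$ on
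$X_{\rm II}^{\rm reg}$, of order $\alpha\leqslant n+1$ and of valence $\ell$,
with:
\[
\ell\leqslant\nu_\alpha(P),\qquad\mu(Q)\geqslant\mu.
\]
In Model II all coordinates have degree $1$, so Theorem~\ref{zero} bounds
$\nu_1$. Together with~\eqref{limits} and Theorem~\ref{global}, it gives:
\[
\mu(Q)-\ell=\nu_1(Q)\leqslant b(Q)\Big(3+\frac{\log(n+1)}{\log(n-2)}\Big)
\leqslant5\,{\sf C}_1\frac\delta n\,\mu(Q).
\]
Consequently:
\begin{equation}\label{low}
\nu_\alpha(P)\geqslant\ell\geqslant\Big(1-5\,{\sf C}_1\frac\delta n\Big)\mu.
\end{equation}

\subsection{Synthesis}
Comparing~\eqref{high} with~\eqref{low} and dividing by $\mu$, we obtain:
\[
3+\frac{\log\kappa}{\log(n-1)}\geqslant
\frac n\delta\cdot\frac{1-5{\sf C}_1\delta/n}{1+{\sf C}_1\delta/n}
\geqslant\frac n\delta-6\,{\sf C}_1.
\]
Since $(1-1/n)^{n/\delta}\geqslant1/4\geqslant1/n$, it follows that:
\[
\kappa\geqslant n^{\frac n\delta-6{\sf C}_1-4}.
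\]
This proves the second part of the Main Theorem. A nonzero negatively twisted
jet differential yields a nonzero untwisted one of the same positive weight,
so the lower bound in~\eqref{twosided} follows as well. \qed

\section{\bf Observations on the remaining gap}\label{S8}

By~\eqref{twosided}, a sequence of degrees $d=d(n)$ admits jet differentials of
order polynomial in $n$, on all smooth hypersurfaces, if and only if
$d\geqslant(1+\varepsilon)n$ for some $\varepsilon>0$. For
$d\geqslant n\log n$ and $n$ large, formula~\eqref{explicit} gives an order
$O(n\log n)$. Since the sections of Theorem~\ref{criterion} are invariant under
reparametrization, \eqref{twosided} holds equally for Demailly--Semple jet
differentials.

The additive constant in the exponent of~\eqref{twosided} is not determined
here. When $n/\delta$ is bounded, our lower bound need not improve on
Diverio's. The vanishing statement concerns very general hypersurfaces, and
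special ones may have differential equations of lower order. We prove nothing
about the base locus of the equations, nor about algebraic degeneracy of
entire curves.

\begin{Openproblem}
{\sl Does $\log\kappa_{n,n+3}/\log n-n$ have a limit as $n\to\infty$? The Main
Theorem shows that this sequence is bounded and that its upper limit is at
most $4$.}
\end{Openproblem}

\end{document}
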